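\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\disc}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
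\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Conformal covariance in the near-critical FK Ising model]{Conformal covariance in the near-critical FK Ising model. Full scaling limit as a massive CLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kemppainen and Smirnov proved that the loop ensemble of the critical FK Ising model and its exploration tree converge to CLE$(16/3)$ and its branching SLE. We prove that the loop ensemble and the tree converge throughout the near-critical window. The mass may have any size, may vary in space and may change sign. The limits form a conformally covariant family. The macroscopic loops and any finite set of branches have a density with respect to their critical law, and all positive and negative moments of this density are finite. The proof is a coarse-graining argument which needs no massive observable.
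\end{abstract}
\maketitle

\section{Introduction}

A planar lattice model at its critical point is expected to have a conformally invariant scaling limit. One can also let the temperature approach its critical value as the mesh tends to zero, at the rate which keeps the correlation length comparable to the size of the domain. This should produce a family of \emph{massive} limits, in which the critical limit is the member of mass zero. Conformal invariance should survive as conformal covariance, the mass transforming as an inverse length.

For the Fortuin--Kasteleyn (FK) representation of the Ising model, the critical picture is complete. Smirnov proved the convergence of a holomorphic observable \cite{Smi}, which led to the convergence of one interface to SLE$(16/3)$ \cite{CDHKS}. Kemppainen and Smirnov \cite{KS} then showed that all the loops, together with their exploration tree, converge to the conformal loop ensemble CLE$(16/3)$ and the branching SLE$(16/3,-2/3)$ of \cite{She}. Recent preprints treat the critical loops for other cluster weights \cite{ADHLM,OAI1}.

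Away from criticality less is known. The program for interfaces was formulated by Makarov and Smirnov \cite{MS}. For percolation, the full near-critical limit was constructed by Garban, Pete and Schramm \cite{GPS}; see \cite{Yao} for its loops. For the FK Ising model, the near-critical window was identified in \cite{DGP,DM}, and Park \cite{Park} proved the convergence of the massive observable. Building on Park's theorem, a recent preprint of OpenAI \cite{OAI2} proves that a single chordal interface converges when the mass is constant. The whole configuration has been studied through subsequential limits, which Garban and Kupiainen \cite{GK} showed to be singular with respect to the critical limit. They conjectured that a single interface is nevertheless absolutely continuous. For the spin interface in a square, Feng \cite{Feng} proved that subsequential limits are equivalent to SLE$(3)$, with densities in every $L^p$.

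In the present article we construct the full near-critical scaling limit of the FK Ising model and prove its conformal covariance.

\subsection{The main theorem}

Let $\Omega$ be a bounded simply connected domain with a marked prime end $a$. Let $(\Omega_\delta,a_\delta)$ be uniformly bounded discrete domains on $\delta\Z^2$ which converge to $(\Omega,a)$ in the Carath\'eodory sense. A \emph{mass} is a bounded measurable function $m:\C\to\R$. We assume that at least one of the following holds.
\begin{itemize}
\item[(A)] The mass vanishes outside a compact subset of $\Omega$.
\item[(B)] The lengths of $\partial\Omega_\delta$ are bounded, and $\C\setminus\Omega_\delta\to\C\setminus\Omega$ in the Hausdorff metric.
\end{itemize}
We call $(\Omega,m)$ \emph{admissible} if such an approximation exists. Condition (A) allows any domain. Condition (B) allows any mass, in particular any constant, in any Jordan domain with rectifiable boundary.

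Let $\P^m_\delta$ be the wired FK Ising measure on $\Omega_\delta$ with edge parameters
\begin{equation}\label{eq:weights}
\frac{p_e}{1-p_e}=\sqrt2\,e^{\delta m_e},
\end{equation}
where $m_e$ is the average of $m$ over the square which has $e$ as a diagonal. Denote the loop ensemble by $\Theta_\delta$ and its exploration tree rooted at $a_\delta$ by $\tree_\delta$. The topologies are described in Section~\ref{ssec:tree}.

\begin{theorem}\label{thm:main}
Assume (A) or (B).
\begin{enumerate}
\item Under $\P^m_\delta$ the pair $(\Theta_\delta,\tree_\delta)$ converges in distribution as $\delta\to0$. The limit law $\mu^m_{\Omega,a}$ depends only on $\Omega$, $a$ and $m|_\Omega$. The branches to any finite set of interior points converge in the capacity parametrization, jointly with this pair.
\item Let $\varphi:\Omega\to\Omega'$ be conformal and onto, and let $m=|\varphi'|\,(m'\circ\varphi)$ in $\Omega$, where $(\Omega',m')$ is admissible. Then $\varphi$ maps $\mu^m_{\Omega,a}$ to $\mu^{m'}_{\Omega',\varphi(a)}$.
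\item Fix $s>0$ and $z_1,\dots,z_k\in\Omega$. In the limit, the joint law of the loops of diameter greater than $s$ and of the entire branches to $z_1,\dots,z_k$ is equivalent to the corresponding law for $m=0$. The density has finite moments of all orders $p\in\R$.
\end{enumerate}
\end{theorem}

For $m=0$ the limit is that of \cite{KS}, so we call $\mu^m_{\Omega,a}$ the \emph{massive CLE$(16/3)$}. Theorem~\ref{thm:transfer} describes it in continuum terms, as a limit of explicit tilts of CLE$(16/3)$. In view of \cite{GK}, one cannot expect part (3) to hold with $s=0$.

\begin{remark}
We do not treat a mass which reaches a boundary of infinite length, although we expect the theorem to hold there too. The result of \cite{OAI2} on one chordal curve with constant mass has no such restriction, and it covers isoradial lattices. We use neither that result nor \cite{Park}.
\end{remark}

\subsection{Fortuin--Kasteleyn representation of the Ising model}

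For the FKG inequality, the comparison of boundary conditions and the Edwards--Sokal coupling, see \cite{Gri}.

\subsubsection{The model}

A \emph{discrete domain} $\Omega_\delta$ is the interior of a simple closed path in $\delta\Z^2$. Each edge $e$ has a state $\omega_e$, equal to $1$ (open) or $0$ (closed), and each vertex $v$ has a spin $\sigma_v=\pm1$. Edges whose midpoint is not in $\Omega_\delta$ are open, and vertices not in $\Omega_\delta$ have spin $+1$. We regard $\P^m_\delta$ as the Edwards--Sokal measure
\[
\P^m_\delta(\sigma,\omega)\propto\prod_{e=xy}\big((1-p_e)\ind_{\omega_e=0}+p_e\ind_{\omega_e=1}\ind_{\sigma_x=\sigma_y}\big).
\]
Its edge marginal is the wired FK Ising measure. Given the edges, the finite clusters carry independent uniform spins. We write $\P=\P^0_\delta$ for the critical measure and $\E$ for its expectation.

The \emph{tile} of an edge $e$ is the square with diagonal $e$. Let $e(z)$ be the edge whose tile contains $z$. For a bounded function $f$ with bounded support, define the \emph{energy observable}
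\begin{equation}\label{eq:X}
X(f)=\frac2\delta\int f(z)\,\big(\omega_{e(z)}-\tfrac12\big)\,\de^2z .
\end{equation}
For any function $U$ of the configuration, let $\P_U$ be the probability measure proportional to $e^U\P$. We may assume that $m$ has bounded support, and then \eqref{eq:weights} says that
\[
\P^m_\delta=\P_{X(m)} .
\]

\subsubsection{Notation}

The \emph{variables in} a set $A\subset\C$ are the spins of the vertices in $A$ and the states of the edges with an endpoint in $A$. A function \emph{lives in} $A$ if it depends only on these variables. Let $\F^A$ be the $\sigma$-algebra generated by all the other variables, and let $\E^A=\E[\,\cdot\,|\F^A]$. A function which lives in $A$ is $\F^{A'}$-measurable when $\dist(A,A')>\delta$. By the Markov property, if $f$ lives in $A$, then $\E^Af$ depends only on the spins of the vertices outside $A$ which have a neighbor in $A$.

Apart from tiles, squares have sides parallel to the axes, and $\lambda S$ is the square $S$ dilated by $\lambda$ about its center. Constants $c,C>0$ may change from line to line. They never depend on the mesh $\delta$ or on the coarse-graining scale $\rho$ introduced below.

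\subsection{Loops, the exploration tree and the critical limit}\label{ssec:tree}

The loops of $\Theta_\delta$ separate the open clusters from the dual-open clusters. Each tile contains two arcs of loops, and the state of its edge determines them.

The branch of $\tree_\delta$ from $a_\delta$ to a target follows a loop until this would disconnect it from the target, and then passes to a new loop; see \cite[Section~1.3]{KS}. Besides the convergence at criticality, we use only the following feature of the construction.
\begin{itemize}
\item[(D)] At each step, the branch continues in a Dobrushin domain which contains the target. The boundary of this domain consists of an open path and a dual-open path, either of which may be a single vertex. The next step is determined by the state of the edge at the tip. This edge is incident to the open path, and its dual is incident to the dual-open path.
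\end{itemize}

As in \cite{KS}, loops and branches are compared after mapping $\Omega_\delta$ conformally onto $\disc$, with the usual normalization at a fixed base point. The diameter in Theorem~\ref{thm:main}(3) is also measured in $\disc$. The distance between two curves, or two loops, is the uniform distance minimized over parametrizations. For trees and loop ensembles we use the associated Hausdorff metrics, and we add the constant loops to every ensemble. These spaces are complete and separable. Thus we forget the capacity parametrization when we consider the whole tree, and keep it for branches to fixed points.

\begin{theorem}[Kemppainen--Smirnov \cite{KS}]\label{thm:KS}
Under $\P$, the pair $(\Theta_\delta,\tree_\delta)$ converges in distribution to the pair $(\Theta,\tree)$ formed by the nested CLE$(16/3)$ and its SLE$(16/3,-2/3)$ exploration tree. The branches to finitely many interior points converge jointly with it in the capacity parametrization. The limit is conformally invariant.
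\end{theorem}

We also use some standard almost sure properties of $\Theta$ \cite{She,MiSh}. Only finitely many loops have diameter above any given positive number. A fixed point lies on no loop, and the loops which wind around it are strictly nested. Each nonconstant loop winds around all the points of some open set.

\subsection{On the structure of the proof of Theorem~\ref{thm:main}}

A magnetic perturbation can be treated by passing to the limit in the density \cite{CGN}. This fails here, because the variance of $X(m)$ grows like $\log(1/\delta)$. We therefore replace $X(m)$ by a coarse version of it.

Cut the plane into squares $S$ of side $\rho$, and replace the energy of each square by its conditional expectation given the configuration outside $3S$. In Section~\ref{sec:energy} we show that the result is of order $\rho$ for every boundary condition, and that a variant of it has a scaling limit.

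The main step, in Section~\ref{sec:apriori}, is to show that passing from scale $\rho$ to scale $2\rho$ changes the law of the large clusters by $O(\rho^b)$ for some $b>0$. There are $O(\rho^{-2})$ terms of size $\rho$. At first order their conditional means vanish. At second order they add up to a quantity of order one, but mixing makes this quantity almost deterministic, so it disappears in the normalization. The remaining fluctuations matter only in the few squares which the large clusters visit.

These errors are summable over dyadic scales, uniformly in $\delta$. Hence the near-critical laws form a Cauchy family. We identify the limit in Section~\ref{sec:law} and finish the proof in Section~\ref{sec:proof}.

Several ideas are borrowed. Approximating a near-critical model by a functional of the critical limit, with a mesoscopic cut-off, is the strategy of \cite{GPS}. The use of a search which rarely visits a given region goes back to Schramm and Steif \cite{SS}. Flower domains, and the fact that four-arm events are negligible compared with the influence of boundary conditions, come from Duminil-Copin and Manolescu \cite{DM}.

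\section{The energy observable and its scaling limit}\label{sec:energy}

\subsection{Results on the critical model}

We use four known results. The first three hold uniformly in the FK boundary conditions.

\begin{itemize}
\item[(I1)] \emph{Crossing estimates} \cite{DHN}. An annulus of fixed shape, large compared with $\delta$, contains an open circuit around its hole with probability at least $c$. The same holds for dual-open circuits. Hence an open or dual-open path crosses an annulus of radii $\delta\le r\le R$ with probability at most $C(r/R)^c$.

\item[(I2)] \emph{Energy density} \cite{HS}. The central edge of a square of side $R$ is open with probability $\frac12+O(\delta/R)$. This is proved for free and wired boundary conditions, and follows for the others by monotonicity.

\item[(I3)] \emph{Four arms.} Four paths, alternately open and dual-open, cross an annulus of radii $\delta\le r\le R$ with probability at most $C(r/R)^{1+c}$. This is \cite[Theorem~1.6(ii),(iv)]{DM}, combined with \cite{HS}, quasi-multiplicativity \cite[Theorem~1.3]{CDH} and mixing \cite[Proposition~2.9]{DM}.

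\item[(I4)] \emph{Mixed boundary conditions} \cite[Theorem~1.3]{CHI}. Let $D$ be a bounded simply connected domain whose boundary is divided into finitely many nondegenerate arcs, each labelled plus, minus or free. Let lattice domains with labelled arcs converge to $D$ in the Carath\'eodory sense. For the critical model in these domains,
\begin{equation}\label{eq:CHI}
\frac2\delta\,\E\big[\omega_{e(z)}-\tfrac12\big]\longrightarrow\langle\eps_z\rangle_D
\end{equation}
locally uniformly in $z\in D$. For conformal $\varphi$, the limit satisfies
\begin{equation}\label{eq:cov}
\langle\eps_z\rangle_D=|\varphi'(z)|\,\langle\eps_{\varphi(z)}\rangle_{\varphi(D)} .
\end{equation}
\end{itemize}
The results (I2) and (I4) are stated in the references in terms of spins. They are translated by the identity $\E[\omega_{xy}-\frac12\,|\,\sigma]=\frac{p_c}2(\sigma_x\sigma_y-\frac1{\sqrt2})$, where $p_c=2-\sqrt2$. We have absorbed an absolute constant into $\langle\eps_z\rangle_D$.

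\subsection{Bounds for arbitrary boundary spins}

The first lemma is standard. It holds near $\partial\Omega_\delta$ as well as in the bulk.

\begin{lemma}\label{lem:mix}
Let $f$ live in a square of side $r\ge\delta$, with $|f|\le1$. Let $A$ be the concentric square of side $R\ge r$. Then any two values of $\E^Af$ differ by at most $C(r/R)^c$.
\end{lemma}

\begin{proof}
Consider first an annulus of fixed shape with minus boundary spins. By (I1), with probability at least $c$ it contains an open circuit which lies between two dual-open circuits. The cluster of this open circuit has spin $+1$ with probability $\frac12$. By the FKG inequality, changing the boundary spins or fixing further spins to be $+1$ can only make a circuit of plus spins more likely.

It suffices to compare arbitrary boundary spins on $A$ with the lowest possible ones. Under the latter, we apply the above in disjoint annuli and find a circuit of plus spins around the small square with probability at least $1-C(r/R)^c$. Couple the two spin configurations monotonically, one vertex at a time, revealing the minus cluster of the boundary in the lower configuration together with its neighbors. The unrevealed region is then bounded by plus spins in both configurations, so we may complete them identically there. If the circuit exists, the spins agree inside it, and the edges can be chosen to agree too.
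\end{proof}

The next lemma does not follow from (I2) by monotonicity, because boundary spins of both signs are not an FK boundary condition.

\begin{lemma}\label{lem:energy}
Let $A\subset\Omega_\delta$ be a square of side $R$ centered at the midpoint of an edge $e$. Then $|\E^A\omega_e-\frac12|\le C\delta/R$.
\end{lemma}

\begin{proof}
We may assume that $R/\delta$ is large. Let $\phi$ be the critical wired FK measure on the edges in $A$. Given $\F^A$, these edges have law $\phi[\,\cdot\,|O]$, where $O$ is the event that no open path joins two boundary vertices of opposite spins.

Let $A_j$, $1\le j\le n$, be the concentric square of side $2^j\delta$, where $R/8<2^n\delta\le R/4$. Let $O_j$ be the event that $O$ holds once all edges in $A_j$ are closed, and put $O_0=O$. Then $O_0\subset O_1\subset\dots\subset O_n$. By (I2), any event $G$ determined by the edges not in $A_j$ satisfies
\[
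\big|\phi[(\omega_e-\tfrac12)\ind_G]\big|\le C2^{-j}\phi[G].
\]
For $j=0$ this holds trivially for every $G$. We apply it to $O_{j+1}\setminus O_j$ for $0\le j<n$, and to $O_n$ with $j=n$.

On $O_{j+1}\setminus O_j$, close the edges in $A_{j+1}$. Two distinct clusters then join the neighborhood of $A_{j+1}$ to the boundary of $A$, one to a plus vertex and one to a minus vertex. So there are four alternating arms across $A_{n-1}\setminus A_{j+2}$, when this annulus is nonempty. The event $O_n$ also occurs, and it is determined by the edges not in $A_n$. Hence (I3) gives
\[
\phi[O_{j+1}\setminus O_j]\le C2^{-(n-j)(1+c)}\phi[O_n].
\]
Writing $\ind_O=\ind_{O_n}-\sum_{j<n}\ind_{O_{j+1}\setminus O_j}$, we get
\[
\big|\phi[(\omega_e-\tfrac12)\ind_O]\big|
\le C\Big(2^{-n}+\sum_{j<n}2^{-j}2^{-(n-j)(1+c)}\Big)\phi[O_n]
\le C2^{-n}\phi[O_n].
\]
Finally, $O$ holds if $O_n$ holds and there is a dual-open circuit in $A\setminus 2A_n$. Both events are decreasing, so $\phi[O]\ge c\,\phi[O_n]$ by the FKG inequality and (I1).
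\end{proof}

Suppose that $f$ is supported in a set of area $O(\rho^2)$, at distance at least $c\rho$ from the complement of a set $B\subset\Omega_\delta$. Lemma~\ref{lem:energy} and \eqref{eq:X} give
\begin{equation}\label{eq:block}
|\E^BX(f)|\le C\|f\|_\infty\,\rho .
\end{equation}

\subsection{Flower domains}

The conditional expectation in \eqref{eq:block} depends on microscopic boundary spins. We now reveal more of the configuration, so that the answer depends only on macroscopic data.

Let $B\subset B'$ be two concentric open discs of different radii, or the images of two such discs under a map conformal near their closures. Assume that $\overline{B'}\subset\Omega$ and that $\delta$ is small. Reveal the edges with no endpoint in $B'$. Starting from their tiles, follow every loop in both directions and reveal the tiles which it visits, stopping when it is about to enter a tile that meets $B$. We call the arcs and entire loops traced in this way \emph{outer arcs}, and their endpoints \emph{tips}.

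Let $\HH$ be generated by the revealed edges and by the spins of the primal vertices along the outer arcs. Then
\begin{equation}\label{eq:sandwich}
\F^A\subset\HH\subset\F^B
\end{equation}
for every $A$ which contains the $2\delta$-neighborhood of $B'$.

The component $D_\delta$ of the unrevealed region which contains $B$ is a \emph{flower domain}, as in \cite{DM}. It is simply connected, and the tips divide its boundary into arcs which are alternately open and dual-open. Given $\HH$, the model in $D_\delta$ has free boundary conditions on the dual-open arcs and a known constant spin on each open arc. In particular, if $f$ has compact support in $B$, then $\E[X(f)|\HH]$ lives in the $2\delta$-neighborhood of $B'$.

The same construction makes sense for $\Theta$. Let $\ell(z,k)$ be the $k$th loop around $z$, counted from the outside. The loops of even depth $k$ represent outer boundaries of open clusters, and we give them independent uniform signs. The \emph{primal side} of $\ell(z,k)$ is its inner side if $k$ is even, and then it carries the sign of $\ell(z,k)$. If $k$ is odd, it is the outer side and carries the sign of $\ell(z,k-1)$, understood as $+1$ for $k=1$.

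The outer arcs of $\Theta$ are the closures of the maximal subarcs of loops which avoid $\overline B$ and meet $\C\setminus B'$. Let $D$ be the component containing $B$ of the complement of the outer arcs in $B'$. At each tip, the boundary arc of $D$ on the primal side is labelled by its sign, and the other arc is free. If there are no tips, the innermost outer arc which is a loop around $B$ determines the label, and the label is plus if there is no such loop.

We call the pair $(B,B')$ \emph{generic} if almost surely no nonconstant loop of $\Theta$ visits $\partial B$ or $\partial B'$ while staying locally in one closed side of that curve. A continuous real function has only countably many local extreme values. So for discs with a given center, almost all pairs of radii are generic. Conformal maps of $\Omega$ preserve genericity.

\begin{proposition}\label{prop:flower}
Suppose that the critical edge configurations are coupled so that $\Theta_\delta\to\Theta$ almost surely. Then the spins can be coupled with the signs of $\Theta$ so that, for every generic pair and every bounded $f$ with compact support in $B$,
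\[
\E[X(f)|\HH]\longrightarrow\int f(z)\,\langle\eps_z\rangle_D\,\de^2z\qquad\text{in probability}.
\]
\end{proposition}

\begin{proof}
It suffices to show that every sequence of meshes has a subsequence along which the convergence is almost sure. On compact subsets of $\Omega$, convergence in the disc is the same as convergence in the plane.

\emph{Step 1: loops and signs.} Suppose that two distinct discrete loops stay within distance $\eta$ of each other along an arc of diameter $d$ in a fixed compact subset of $\Omega$. Then at least $cd/\eta$ squares of a grid of spacing $\eta$ have four alternating arms from distance $C\eta$ to distance $d/4$. By (I3), the expected number of such squares is at most $C_d\,\eta^{-1+c}$. So the event has probability at most $C_d\,\eta^c$, uniformly in $\delta\le\eta$. After passing to a subsequence, it follows that almost surely each nonconstant loop of $\Theta$ is approximated by exactly one discrete loop for small $\delta$.

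Let $z$ run over a countable dense set. Winding numbers around $z$ converge, so the $k$th discrete loop $\ell_\delta(z,k)$ around $z$ converges to $\ell(z,k)$. Moreover, $\ell_\delta(z,k)=\ell_\delta(z',k')$ for small $\delta$ if $\ell(z,k)=\ell(z',k')$. Enumerate the pairs $(z,k)$ and attach independent uniform signs to them. Give each loop of even depth, discrete or not, the sign of the first pair which represents it. This defines spins with the correct law. The primal side of $\ell_\delta(z,k)$ and its sign eventually agree with those of $\ell(z,k)$.

\emph{Step 2: outer arcs and tips.} Only finitely many subarcs of loops of $\Theta$ cross $B'\setminus B$. By genericity, an outer arc which reaches $\partial B'$ also leaves $\overline{B'}$, and at a tip the loop enters $B$ immediately. Thus each nonconstant outer arc is a limit of discrete outer arcs, with converging tips. Conversely, a nonconstant limit of discrete outer arcs avoids $B$ and meets $\C\setminus B'$. By genericity it cannot touch $\partial B$ at an interior time, so it is an outer arc of $\Theta$. Hence the discrete tips converge to the tips of $\Theta$, and their number is eventually the same.

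The tips of $\Theta$ are distinct points. Otherwise four macroscopic strands would meet at a point of $\partial B$. This has probability zero by (I3), since $\partial B$ is covered by $O(1/\eta)$ squares of side $\eta$.

\emph{Step 3: domains.} By Step~2, the union of the revealed tiles converges in the Hausdorff metric to the union of $\C\setminus B'$ and the outer arcs of $\Theta$. Therefore $D_\delta\to D$ in the Carath\'eodory sense.

Each tip is accessible from the center along a radius of $B$, extended in the discrete case by a path of length $O(\delta)$. By Beurling's estimate, the uniformizing map of $D_\delta$ sends a final piece of this path of length $\eta$ to a set of diameter $O(\sqrt\eta)$, uniformly in $\delta$. So the tips converge as prime ends. Their limits are distinct prime ends, because the radii land at distinct points. The labels converge by Step~1. The claim now follows from \eqref{eq:CHI} and \eqref{eq:X}.
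\end{proof}

\section{A priori bounds for tilted measures}\label{sec:apriori}

\subsection{The search for large clusters}

Let $\Gamma$ be a union of $n\ge1$ horizontal or vertical lines, which may depend on $\delta$. Call an open or dual-open cluster \emph{marked} if it has a vertex within distance $\delta$ of $\Gamma$. The boundary cluster contains all vertices outside $\Omega_\delta$, so it is marked.

The \emph{search} queries one edge at a time. In some fixed order, it picks the first unqueried edge of $\Omega_\delta$ such that the edge or its dual is incident to a vertex already known to be in a marked cluster. It stops when there is no such edge. Let $\G=\G(\Gamma)$ be the $\sigma$-algebra generated by the queries and their answers.

For two measures equivalent to $\P$, put
\[
d_\G(\mu,\nu)=\sup_{G\in\G,\ \P(G)>0}\Big|\log\log\frac e{\mu(G)}-\log\log\frac e{\nu(G)}\Big| .
\]
This satisfies the triangle inequality. If $d_\G(\mu,\nu)\le\eta<1$, then for all $G\in\G$,
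\begin{equation}\label{eq:dG}
|\mu(G)-\nu(G)|\le\eta,\qquad \mu(G)\le e\,\nu(G)^{1-\eta}.
\end{equation}
The first bound holds because $x\log(e/x)\le1$ on $(0,1]$, and the second because $e^{-\eta}\ge1-\eta$.

\subsection{Comparison of two local potentials}

Let $\rho$ be a power of two with $4\delta\le\rho\le1$. Let $\Sq_\rho$ be the set of dyadic squares of side $\rho$ which meet $\Omega_\delta\cap\operatorname{supp}m$. Under (A) or (B), for small $\delta$ and all $r\ge\rho$,
\begin{equation}\label{eq:count}
\#\Sq_\rho\le C\rho^{-2},\qquad
\#\{S\in\Sq_\rho:\dist(S,\partial\Omega_\delta)\le r\}\le Cr\rho^{-2}.
\end{equation}

\begin{definition}
A \emph{potential} of scale $\rho$ and range $L\ge1$ is a family $(U_S)_{S\in\Sq_\rho}$ such that $U_S$ lives in $LS$ and $|U_S|\le L\rho$. We write $U=\sum_SU_S$. Two such potentials \emph{match at} $S$ if $\E^{LS}U_S=\E^{LS}U'_S$. They \emph{match} if they do so at all but at most $L/\rho$ squares.
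\end{definition}

\begin{proposition}\label{prop:compare}
There is an absolute constant $b>0$ such that matching potentials of scale $\rho$ and range $L$ satisfy
\[
d_\G(\P_U,\P_{U'})\le C\rho^b .
\]
Here $C$ depends only on $L$, $n$, the bound on the domains and the constants in \eqref{eq:count}.
\end{proposition}

\begin{proof}
Let $K=\rho^{-\alpha}$, where the absolute constant $\alpha\in(0,\frac18]$ is chosen in Step~3. Since $|U|,|U'|\le C/\rho$, we may assume that $\rho$ is small, and in particular that $K\ge10L$.

Put $Z_S=U'_S-U_S$ and $U^t_S=U_S+tZ_S$ for $t\in[0,1]$. Write $\P_t$ for the measure tilted by $U^t$, and $\E_t$ for its expectation. Then
\begin{equation}\label{eq:deriv}
\frac{\de}{\de t}\P_t(G)=\Cov_t\Big(\ind_G,\sum_SZ_S\Big).
\end{equation}
We split each term as
\[
Z_S=\E_t[Z_S|\F^{KS}]+Y_S .
\]

\emph{Step 1: the conditional means.} We claim that, uniformly over all configurations,
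\begin{equation}\label{eq:means}
\sum_S\E_t[Z_S|\F^{KS}]=\mathrm{const}+O(K^{-c}),
\end{equation}
where ``const'' denotes a nonrandom number and $c\in(0,1]$ is absolute.

Fix $S$ and put $A=KS$. Let $W$ be the sum of the $U^t_{S'}$ with $\dist(LS',A)\le\delta$. Then $U^t-W$ is $\F^A$-measurable and $|W|\le CK^2\rho\le1$. Expanding the exponential gives
\begin{equation}\label{eq:expand}
\E_t[Z_S|\F^A]=\frac{\E^A[Z_Se^W]}{\E^A[e^W]}
=\E^AZ_S+\E^A[Z_SW]-\E^AZ_S\,\E^AW+O(K^4\rho^3).
\end{equation}

Suppose that the potentials match at $S$, so that $\E^{LS}Z_S=0$. Then $\E^AZ_S=0$. Also $\E^A[Z_SU^t_{S'}]=0$ whenever $\dist(LS',LS)>\delta$, because $U^t_{S'}$ is then $\F^{LS}$-measurable. Only boundedly many terms of $Z_SW$ remain. Their sum is $O(\rho^2)$ and lives in $4LS$. By Lemma~\ref{lem:mix}, the right-hand side of \eqref{eq:expand} is
\[
\mathrm{const}+O(\rho^2K^{-c}+K^4\rho^3).
\]
If they do not match at $S$, we apply Lemma~\ref{lem:mix} to $Z_S$ itself and get
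\[
\mathrm{const}+O(\rho K^{-c}+K^2\rho^2).
\]
There are $O(\rho^{-2})$ squares of the first kind and $O(\rho^{-1})$ of the second. Since $K^4\rho\le K^{-4}$, this proves \eqref{eq:means}.

\emph{Step 2: the fluctuations.} The variable $Y_S$ lives in $2KS$, satisfies $|Y_S|\le C\rho$, and has $\E_t[Y_S|\F^{KS}]=0$. Let $T_S$ be the event that the search queries an edge in $KS$. Until it does so, the search uses only other edges. Hence $G\setminus T_S\in\F^{KS}$ for every $G\in\G$, and so $\E_t[\ind_GY_S]=\E_t[\ind_G\ind_{T_S}Y_S]$. Therefore
\begin{equation}\label{eq:M}
\Cov_t\Big(\ind_G,\sum_SY_S\Big)=\Cov_t(\ind_G,M),\qquad M=\sum_S\ind_{T_S}Y_S .
\end{equation}

Let $N=\sum_S\ind_{T_S}$. Divide $\Sq_\rho$ into $J\le CK^2$ classes so that the squares $3KS$ are disjoint within each class. Fix a class, and let $M_0$ be its contribution to $M$. Let $S_1,S_2,\dots$ be the squares of the class for which $T_S$ occurs, in the order in which the search first enters $KS$.

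The event $\{S_j=S\}$ belongs to $\F^{KS}$. On this event, the earlier squares $S_i$ and the variables $Y_{S_i}$, $i<j$, are $\F^{KS}$-measurable as well. Thus the $Y_{S_j}$ are martingale differences bounded by $C\rho$, and there are at most $N$ of them. Hoeffding's lemma gives
\[
\E_t\exp(\lambda M_0-C\lambda^2\rho^2N)\le1\qquad(\lambda\in\R).
\]
By the Cauchy--Schwarz inequality, $\E_te^{\lambda M_0}\le(\E_te^{C\lambda^2\rho^2N})^{1/2}$. We take $\lambda=\pm KJ$ and average over the classes, using convexity. This yields
\begin{equation}\label{eq:expM}
\E_te^{K|M|}\le2\big(\E_te^{CK^6\rho^2N}\big)^{1/2}.
\end{equation}

\emph{Step 3: few squares are visited.} By \eqref{eq:count}, at most $C\rho^{-3/2}$ squares lie within distance $2\rho^{1/2}$ of $\Gamma\cup\partial\Omega_\delta$. Consider any other square $S$. Let $I_S$ be the event that an open or dual-open path joins $2KS$ to the boundary of the concentric square of side $\rho^{3/4}$. Then $T_S\subset I_S$. Since $K\rho\le\rho^{7/8}$, (I1) gives $\P(I_S)\le C\rho^c$.

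Let $Q_S$ be the concentric square of side $\rho^{1/2}$. Lemma~\ref{lem:mix} gives $\P(I_S|\F^{Q_S})\le C\rho^c$. At most $C/\rho$ terms of $U^t$ fail to be $\F^{Q_S}$-measurable, so their sum is bounded by a constant. Consequently
\[
\P_t(I_S|\F^{Q_S})\le C\rho^\gamma,
\]
where $\gamma\in(0,\frac12]$ is absolute and does not depend on $\alpha$.

Divide these squares into $J'\le C/\rho$ classes so that the squares $2Q_S$ are disjoint within each class. A class has at most $C/\rho$ members. Let $0\le\lambda\le1/\rho$ and $u=\lambda\rho^2J'$, so that $u\le C\lambda\rho\le C$. By convexity and successive conditioning,
\[
\E_te^{\lambda\rho^2N}\le e^{C\lambda\rho^{1/2}}\big(1+C\rho^\gamma(e^u-1)\big)^{C/\rho}\le e^{C\lambda\rho^\gamma}.
\]
We choose $\alpha=\gamma/6$, so that $K^6=\rho^{-\gamma}$. Then \eqref{eq:expM} shows that $\E_te^{K|M|}\le C$.

\emph{Step 4: conclusion.} By \eqref{eq:means} and \eqref{eq:M}, the derivative \eqref{eq:deriv} equals $\Cov_t(\ind_G,M')$ for all $G\in\G$, where $M'=M+O(K^{-c})$. We have $\E_t\exp(K^c|M'|)\le C$. Jensen's inequality for $\P_t(\,\cdot\,|G)$ gives
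\[
\E_t\big[\,|M'|\;\big|\,G\big]\le K^{-c}\log\frac C{\P_t(G)} .
\]
Using this for $G$ and for the whole space, we obtain
\[
\Big|\frac{\de}{\de t}\P_t(G)\Big|\le CK^{-c}\,\P_t(G)\log\frac e{\P_t(G)} .
\]
Integration over $t\in[0,1]$ proves the proposition with $b=c\alpha$.
\end{proof}

\subsection{From the lattice scale to a mesoscopic scale}

For $S\in\Sq_\rho$, define
\[
U^\rho_S=\begin{cases}\E^{3S}X(m\ind_S)&\text{if }9S\subset\Omega_\delta,\\ 0&\text{otherwise.}\end{cases}
\]
This function lives in $4S$, and $|U^\rho_S|\le C\|m\|_\infty\rho$ by \eqref{eq:block}. So $U^\rho$ is a potential whose range does not depend on $\rho$ or $\delta$.

\begin{corollary}\label{cor:coarse}
For every dyadic $\rho\in[4\delta,1]$, we have $d_\G(\P^m_\delta,\P_{U^\rho})\le C\rho^b$.
\end{corollary}

\begin{proof}
Fix $L$ large enough. By \eqref{eq:count}, at each scale $r$ only $O(1/r)$ squares $S\in\Sq_r$ fail to satisfy $9S\subset\Omega_\delta$.

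Let $r_0\in[4\delta,8\delta)$ be dyadic. The family $X(m\ind_S)$, $S\in\Sq_{r_0}$, is a potential of scale $r_0$. It matches $U^{r_0}$, and its sum differs from $X(m)$ by a constant.

Next let $r\ge r_0$. For $T\in\Sq_{2r}$, let $\widetilde U_T$ be the sum of $U^r_S$ over the squares $S\subset T$. This is a potential of scale $2r$ with sum $U^r$. If $9T\subset\Omega_\delta$, then $9S\subset\Omega_\delta$ and $3S\subset3T$ for each of these squares, so
\[
\E^{3T}\widetilde U_T=\E^{3T}X(m\ind_T)=U^{2r}_T .
\]
Thus $\widetilde U$ matches $U^{2r}$. We apply Proposition~\ref{prop:compare} at each of the scales $r_0,2r_0,\dots,\rho$ and sum the geometric series.
\end{proof}

\section{Determining the law of the limit}\label{sec:law}

\subsection{A potential with a scaling limit}

Call a dyadic square $S$ of side $\rho$ \emph{interior} if the closure of $9S$ lies in $\Omega$. For each interior square fix a generic pair of discs centered at the center of $S$, with radii in $(\rho,2\rho)$ and $(3\rho,4\rho)$. Let $\HH_S$ and $D_S$ be the associated $\sigma$-algebra and continuum flower domain. Put
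\begin{equation}\label{eq:V}
V^\rho=\sum_{S\text{ interior}}\E[X(m\ind_S)|\HH_S],\qquad
\V^\rho=\sum_{S\text{ interior}}\int_Sm(z)\,\langle\eps_z\rangle_{D_S}\,\de^2z .
\end{equation}
The second sum is a function of $\Theta$ and its signs, and involves no lattice.

\begin{lemma}\label{lem:V}
Fix $\rho$. For all small $\delta$, the variable $V^\rho$ is bounded uniformly in $\delta$ and
\begin{equation}\label{eq:close}
d_\G(\P^m_\delta,\P_{V^\rho})\le C\rho^b .
\end{equation}
In the coupling of Proposition~\ref{prop:flower}, $V^\rho\to\V^\rho$ in probability.
\end{lemma}

\begin{proof}
For small $\delta$, every interior square satisfies $9S\subset\Omega_\delta$. By \eqref{eq:sandwich} and \eqref{eq:block}, the term $V^\rho_S$ lives in $9S$ and is bounded by $C\rho$. Moreover,
\[
\E^{9S}V^\rho_S=\E^{9S}X(m\ind_S)=\E^{9S}U^\rho_S .
\]
The other squares of $\Sq_\rho$ lie within distance $C\rho$ of $\partial\Omega_\delta$ for small $\delta$. Under (A) this is because every point of $\partial\Omega$ is a limit of points of $\partial\Omega_\delta$. Under (B) it follows from the convergence of the complements. Hence $V^\rho$ matches $U^\rho$, by \eqref{eq:count}. Now \eqref{eq:close} follows from Proposition~\ref{prop:compare} and Corollary~\ref{cor:coarse}. The last claim is Proposition~\ref{prop:flower}, applied to finitely many squares.
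\end{proof}

\subsection{Transfer of convergence from the critical point}

Let $\xi_\delta$ be a function of the edge configuration, with values in a fixed complete separable metric space. Assume that under the critical measure $(\xi_\delta,\Theta_\delta)$ converges in distribution to $(\xi,\Theta)$. Add independent signs to $\Theta$, and define $\nu^\rho$ by
\begin{equation}\label{eq:tilt}
\int\Phi\,\de\nu^\rho=\frac{\E\big[\Phi(\xi)\,e^{\V^\rho}\big]}{\E\big[e^{\V^\rho}\big]} .
\end{equation}
We say that $\xi_\delta$ is \emph{searchable} if it is $\G(\Gamma_\delta)$-measurable, where the number of lines in $\Gamma_\delta$ is bounded. It is \emph{almost searchable} if for every $s>0$ there is a searchable $\xi^s_\delta$ such that $\dist(\xi_\delta,\xi^s_\delta)\le s$ in every configuration, for small $\delta$.

\begin{theorem}\label{thm:transfer}
If $\xi_\delta$ is almost searchable, then the weak limit $\nu=\lim_{\rho\to0}\nu^\rho$ exists, and the law of $\xi_\delta$ under $\P^m_\delta$ converges weakly to $\nu$.

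If $\xi_\delta$ is searchable, then the total variation distance between $\nu$ and $\nu^\rho$ is at most $C\rho^b$. In this case $\nu$ is equivalent to the law of $\xi$, and the density has finite moments of all real orders.
\end{theorem}

\begin{proof}
By Skorokhod's representation theorem and Lemma~\ref{lem:V}, the law of $\xi_\delta$ under $\P_{V^\rho}$ converges to $\nu^\rho$ for each fixed $\rho$. Let $\nu_\delta$ be its law under $\P^m_\delta$, and let $d_{BL}$ be the bounded Lipschitz metric on probability measures. We apply \eqref{eq:close} and \eqref{eq:dG} to $\xi^s_\delta$ and get
\begin{equation}\label{eq:BL}
\limsup_{\delta\to0}d_{BL}(\nu_\delta,\nu^\rho)\le2s+C_s\rho^b .
\end{equation}
The right-hand side can be made arbitrarily small by choosing first $s$ and then $\rho$. So $(\nu_\delta)$ is Cauchy. The metric $d_{BL}$ is complete, so $\nu_\delta$ converges to some $\nu$, and \eqref{eq:BL} shows that $\nu^\rho\to\nu$.

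Suppose now that $\xi_\delta$ is searchable. The bound in total variation holds for small $\delta$ by \eqref{eq:close} and \eqref{eq:dG}, and it passes to weak limits. Given $\eta\in(0,1)$, fix $\rho$ so that the right-hand side of \eqref{eq:close} is at most $\eta$. The density of $\P_{V^\rho}$ with respect to $\P$ is bounded above and below uniformly in $\delta$. So \eqref{eq:dG} gives
\[
\P^m_\delta(G)\le C_\eta\,\P(G)^{1-\eta},\qquad \P(G)\le C_\eta\,\P^m_\delta(G)^{1-\eta}
\]
for all $G\in\G(\Gamma_\delta)$ and small $\delta$. The last claim follows from Lemma~\ref{lem:app}.
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1) and (3)]
We check the hypotheses of Theorem~\ref{thm:transfer}. Convergence at criticality is Theorem~\ref{thm:KS}.

Let $\Gamma$ consist of the lines of a square grid of spacing $r$ which meet a fixed disc containing all the domains. A connected subset of $\overline{\Omega_\delta}$ of Euclidean diameter greater than $2r$ meets $\Gamma$. On the other hand, by Beurling's estimate, a connected subset of $\Omega_\delta$ of Euclidean diameter at most $10r$ has diameter at most $C\sqrt r$ in $\disc$.

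\emph{Loops.} A loop which meets $\Gamma$ runs along a marked cluster, so the search finds it. Every other loop is within distance $C\sqrt r$ of a constant loop. Hence $\Theta_\delta$ is almost searchable, and for each $s>0$ the collection of loops of diameter greater than $s$ is searchable.

\emph{The tree.} Stop each branch when the Dobrushin domain in (D) first has Euclidean diameter at most $10r$. Before that time, one of its two boundary paths has diameter greater than $2r$ and so lies in a marked cluster. The edge at the tip is therefore queried by the search. By induction on the steps, all the stopped branches are $\G(\Gamma)$-measurable. Each full branch is within distance $C\sqrt r$ of its stopped version. Hence $\tree_\delta$ is almost searchable.

\emph{A branch to a fixed point.} Add to $\Gamma$ the horizontal line through the target. At every step, the boundary of the Dobrushin domain surrounds the target and so meets this line. The same induction shows that the entire branch is searchable. Its capacity parametrization is a function of the branch.

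Part (1) now follows from Theorem~\ref{thm:transfer}. By \eqref{eq:V} and \eqref{eq:tilt}, the limit depends only on $\Omega$, $a$ and $m|_\Omega$.

For part (3), note that for all but countably many $s$ there is almost surely no loop of diameter exactly $s$, under both $\mu^0_{\Omega,a}$ and $\mu^m_{\Omega,a}$. For such $s$, selecting the loops of diameter greater than $s$ is an almost surely continuous operation under both laws. So the second part of Theorem~\ref{thm:transfer} applies to these loops together with the $k$ branches. For an exceptional $s$, the density is a conditional expectation of the density for a smaller value, and Jensen's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (2)]
Suppose first that $m$ and $m'$ have compact supports in $\Omega$ and $\Omega'$. Let $\rho$ be small. Then each dyadic square $S$ which meets the support of $m$ is interior, and all the squares $9S$ lie in a fixed compact set on which $\varphi$ is bi-Lipschitz.

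Consider the model on discrete domains which approximate $\Omega'$. The image under $\varphi$ of the pair of discs attached to $S$ is a generic pair in $\Omega'$. Let $\HH'_S$ be its $\sigma$-algebra. For each dyadic square $T$ of side $\rho$, put
\[
V'_T=\sum_S\E\big[X(m'\ind_{T\cap\varphi(S)})\,\big|\,\HH'_S\big].
\]
The number of nonzero terms is bounded. By \eqref{eq:block} and \eqref{eq:sandwich}, for small $\delta$ this is a potential of scale $\rho$ whose range $L$ does not depend on $\rho$, and $\E^{LT}V'_T=\E^{LT}X(m'\ind_T)$. So it matches the potential $U^\rho$ of the mass $m'$, and it satisfies the bound \eqref{eq:close} in $\Omega'$.

By conformal invariance at criticality, we may take the critical limit in $\Omega'$ to be $\varphi(\Theta,\tree)$, with the same signs. Its flower domains are then the $\varphi(D_S)$. By Proposition~\ref{prop:flower}, the sum $V'$ converges as $\delta\to0$ to
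\[
\sum_S\int_{\varphi(S)}m'(w)\,\langle\eps_w\rangle_{\varphi(D_S)}\,\de^2w
=\sum_S\int_Sm'(\varphi(z))\,|\varphi'(z)|\,\langle\eps_z\rangle_{D_S}\,\de^2z
=\V^\rho ,
\]
where we used \eqref{eq:cov}. Thus $V'$ has the properties listed in Lemma~\ref{lem:V}, and these are all that the proof of Theorem~\ref{thm:transfer} uses. It follows that $\mu^{m'}_{\Omega',\varphi(a)}$ is the limit as $\rho\to0$ of the law of $\varphi(\Theta,\tree)$ tilted by $e^{\V^\rho}$. This limit is the image of $\mu^m_{\Omega,a}$ under $\varphi$.

In the general case, let $A_j$ be compact subsets of $\Omega$ whose interiors increase to $\Omega$, and put $m_j=m\ind_{A_j}$. The bounds \eqref{eq:count} for $m$ imply the same bounds for $m_j$. So the constants in \eqref{eq:BL} can be chosen independently of $j$. For fixed $\rho$ and large $j$, the masses $m$ and $m_j$ agree on all interior squares and define the same $\V^\rho$. Hence
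\[
\limsup_{j\to\infty}d_{BL}\big(\mu^{m_j}_{\Omega,a},\mu^m_{\Omega,a}\big)\le4s+2C_s\rho^b
\]
for all $s$ and $\rho$, and therefore $\mu^{m_j}_{\Omega,a}\to\mu^m_{\Omega,a}$. The same holds in $\Omega'$ for the masses $m'\ind_{\varphi(A_j)}$. We conclude by letting $j\to\infty$ in the compactly supported case.
\end{proof}

\appendix

\section{Auxiliary result on densities}

\begin{lemma}\label{lem:app}
Let $\mu_\delta\to\mu$ and $\nu_\delta\to\nu$ be weakly convergent probability measures on a complete separable metric space. Suppose that for every $\eta\in(0,1)$ there is $C_\eta$ such that
\[
\mu_\delta(G)\le C_\eta\,\nu_\delta(G)^{1-\eta},\qquad\nu_\delta(G)\le C_\eta\,\mu_\delta(G)^{1-\eta}
\]
for all Borel sets $G$ and all small $\delta$. Then $\mu$ and $\nu$ are equivalent, and $\int(\de\mu/\de\nu)^p\,\de\nu<\infty$ for every $p\in\R$.
\end{lemma}

\begin{proof}
Let $f_\delta=\de\mu_\delta/\de\nu_\delta$. Taking $G=\{f_\delta>t\}$ gives $\nu_\delta(f_\delta>t)\le(C_\eta/t)^{1/\eta}$. So $\int f_\delta^p\,\de\nu_\delta$ stays bounded as $\delta\to0$, for each $p>1$. By H\"older's inequality and weak convergence,
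\[
\Big|\int g\,\de\mu\Big|\le C_p\Big(\int|g|^{p/(p-1)}\,\de\nu\Big)^{(p-1)/p}
\]
for all bounded continuous $g$. Hence $\mu$ has a density $f\in L^p(\nu)$. Exchanging the roles of the two measures shows that $\nu\ll\mu$ and that $\int f^{1-p}\,\de\nu<\infty$ for every $p>1$.
\end{proof}

\end{document}
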